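# An elliptic curve in the periods of certain Feynman graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Panzer and Schnetz conjectured that a primitively log divergent $\phi^4$ graph with $c_2$ invariant $-1$ has a multiple zeta value as its period. For every sufficiently large loop number we construct such a graph whose motivic period is not mixed Tate: it involves the first cohomology of the elliptic curve with $j=-1/15$. The graphs are double triangle expansions of the zigzag graph $ZZ_5$. The middle cohomology of their hypersurface complements has a Tate piece of maximal weight.

## Introduction

Multiple zeta values occur again and again among the periods of primitively log divergent graphs [BK]. Bloch, Esnault and Kreimer [BEK] attached a mixed Hodge structure to each such period and proposed to single out the graphs for which its piece of maximal weight is Tate. For the complement of the graph hypersurface, this piece is Tate for wheels [BEK], generalized zigzag graphs [Do] and denominator reducible graphs [BDo]. It is not always Tate: for a graph with eight loops it comes from a K3 surface [BS1, BDo].

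In that example the failure is visible in the top weight, and the $c_2$ invariant detects it. So one could still hope that the top piece decides the nature of the period. Panzer and Schnetz made this precise: a $\phi^4$ graph with $c_2=-1$ should have a multiple zeta value as its period ([PS], Section 1.4; see also [Sch3]). We show that the top piece does not decide. Put
$$E:\quad y^2=x(1-x)(y-1).$$
This is an elliptic curve with $j=-1/15$, isomorphic over $\mathbb C$ to $X_1(15)$.

**Theorem.** *For $n\ge1$ there is a primitively log divergent $\phi^4$ graph $EZ_n$ with $N=2n+28$ edges and the following properties.*

1. *Its completion is a double triangle descendant of $K_5$, its $c_2$ invariant is $-1$, and its graph hypersurface $X$ satisfies*
$$\mathrm{gr}^W_{max}H^{N-1}(\mathbb P^{N-1}\setminus X)\cong\mathbb Q(3-N).$$
2. *For all sufficiently large $n$, a Tate twist of $H^1(E)$ is a subquotient of every mixed Hodge structure through which its motivic period factors.*

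The theorem is unconditional. Passing to real numbers requires the period conjecture, which [PS] also assume. Values of multiple polylogarithms at algebraic points come from mixed Tate motives over number fields, so we obtain the following.

**Corollary.** *Assume Grothendieck's period conjecture. For large $n$ the period of $EZ_n$ is not a $\overline{\mathbb Q}$-linear combination of multiple zeta values, or of values of multiple polylogarithms at algebraic points. In particular, the conjecture of Panzer and Schnetz is false.*

Elliptic curves are conjectured never to occur as $c_2$ invariants in $\phi^4$ theory ([BS2], Conjecture 26). By the theorem, they do occur in the periods.

The closest earlier result is that of Brown and Duhr [BDu], who found a double integral of $d\log$ forms with an elliptic curve below its top weight. Their example is not the period of a graph. We use Schnetz's graphical functions [Sch2], the "Easy" integral of [DD+], and regularized and single-valued integration in the spirit of Brown and Dupont [BDp]. Single-valued integrals of alternating words also underlie the proof of the zigzag conjecture [BS3].

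Chapter 1 collects the tools. In Chapter 2 we define $EZ_n$, prove part 1, and write the period as a five-dimensional integral. In Chapter 3 we find a twist of $H^1(E)$ that occurs at most once in the resulting Hodge structure. A positive integral shows that the Betti class detects it. An asymptotic computation shows that the de Rham class generates it for large $n$. We do not determine the smallest such $n$.

# Chapter 1. Preliminaries

## 1.1 Graph polynomials

Let $\Gamma$ be a connected graph with $N$ edges. Its polynomial is $\Psi=\sum_T\prod_{e\notin T}t_e$, summed over spanning trees, and $X_\Gamma\subset\mathbb P^{N-1}$ is the zero locus. The graph is *primitively log divergent* if $N=2h_1(\Gamma)$ and every nonempty proper subgraph has more than twice as many edges as loops. Its period is then the integral of $\Omega/\Psi^2$ over the positive simplex. It is a $\phi^4$ graph if all degrees are at most four. The invariant $c_2(\Gamma)$ is $q^{-2}$ times the number of zeros of $\Psi$ in $\mathbb F_q^N$, taken modulo $q$.

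Let $y,y'$ be adjacent vertices of degree four with exactly two common neighbours $j,k$. The *double triangle reduction* $[y\,y';j\,k]$ contracts the edge $yy'$, makes the two resulting double edges simple, and adds the edge $jk$. A simple 4-regular graph is a *descendant* of $K_5$ if such reductions lead from it to $K_5$ through simple graphs.

**Theorem 1.1.1.**

1. *Deleting a vertex from a descendant of $K_5$ gives a primitively log divergent $\phi^4$ graph.*
2. *Let $\Gamma'$ be a double triangle reduction of $\Gamma$, both primitively log divergent. Then $c_2(\Gamma)=c_2(\Gamma')$. The Hodge structure $H^{N-1}(\mathbb P^{N-1}\setminus X_\Gamma)(N-3)$ has weights $\le0$, and its $\mathrm{gr}^W_0$ agrees with that for $\Gamma'$.*

**Proof.** For part 1 see [Sch1, LMY]. The statement on $c_2$ is [BS1], Corollary 34. By [BY], Theorem 35, the seventh denominator of $\Gamma$ is, up to sign, the fifth denominator of $\Gamma'$. By [BDo], Theorem 2, the weight bound holds, and the piece in question is determined by the $k$-th denominator for any $k\ge3$ for which it is defined. ∎

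## 1.2 Periods

Variations of mixed Hodge structure are admissible. Mixed Hodge modules [Sa] are shifted so that variations lie in degree zero. A *constituent* is a simple subquotient.

Let $\mathbf G$ be the Tannaka group of graded-polarizable rational mixed Hodge structures. For $\omega\in M_{\mathbb C}$ and rational $\sigma\in M^\vee$, let $[M,\omega,\sigma]$ be the function $\gamma\mapsto\sigma(\gamma\omega)$ on $\mathbf G(\mathbb C)$. Every motivic period has an image among these matrix coefficients [Br2].

Write $\langle\omega\rangle$ for the smallest rational subobject containing $\omega$, and $\sigma^\perp$ for the largest one killed by $\sigma$. The *minimal object*
$$\langle\omega\rangle/(\langle\omega\rangle\cap\sigma^\perp)$$
depends only on the function. It is therefore a subquotient of every $M$ representing that function. A *unit* is a nonzero matrix coefficient of some $\mathbb Q(m)$, and $\doteq$ means equality up to a unit. Units change the minimal object only by a Tate twist.

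A *Hodge function* is the version with parameters. It is a triple $(\mathcal V,\phi,\sigma)$ consisting of a variation on a dense open part of a real variety, an algebraic section $\phi$, and a rational flat section $\sigma$ of $\mathcal V^\vee$ over the real parameter domain. Triples related, on each chamber of that domain, by morphisms of variations are identified. Minimal variations are defined as above.

We need the rules of calculus in this setting. Let $U$ be a smooth affine real variety of dimension $d$ with a finite map $g:U\to\mathbb G_m^r$. Let $\mathcal L$ be the pull-back of the logarithm sheaf. It has rank one over $\mathbb Q[[2\pi is_1,\dots,2\pi is_r]]$ and has a generator $g^s\in F^0$. Moreover $\mathcal L/(s)=\mathbb Q(0)$, and $(s)\mathcal L$ has negative weights. Suppose we are given:

- the complement $j:U'\to U$ of a hypersurface, possibly empty;
- a variation $\mathcal V$ on $U'$ and an algebraic $d$-form $\omega$ with values in $\mathcal V$;
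- a locally finite $d$-cycle $\sigma$ in $U'(\mathbb C)$ with coefficients in $\mathcal V^\vee$, closed in $U(\mathbb C)$ and carrying a branch of $\log g$.

The map
$$\mathrm{can}:H^d_c(U,Rj_*(\mathcal V\otimes\mathcal L))\longrightarrow H^d(U',\mathcal V\otimes\mathcal L)$$
is bijective after inverting finitely many nonzero linear forms in $s$. Indeed, on a suitable normal crossings compactification, every point at infinity of $U$ lies on a component along which some $g_i$ has a zero or a pole. Put
$$Z(s):\ \gamma\longmapsto\sigma\bigl(\mathrm{can}^{-1}\gamma(g^s\omega)\bigr).$$
On a general rational line in the variables $s$, the constant term of $Z$ is a matrix coefficient of $H^d(U',\mathcal V\otimes\mathcal L/(s)^K)$ for large $K$. At $\gamma=1$ we have the usual regularization of twisted cycles. It gives the Taylor series of $\int_\sigma g^s\omega$ if this integral converges absolutely for $s$ near $0$.

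**Lemma 1.2.1.**

1. *Restrict the data to $U_1\subset U'$, adding functions $g'$ such that $(g,g')$ is finite on $U_1$. The new series $Z(s,s')$ restricts to $Z(s)$ on $s'=0$.*
2. *Let $U'=U=\overline U\setminus B$, with $\overline U$ smooth and $B$ a normal crossings divisor. Suppose that $\mathcal V$ and $\omega$ extend to $\overline U$ and that $\sigma$ has compact closure there. Then $Z$ is a power series and $Z(0)=[H^d(\overline U,B;\mathcal V),\omega,\sigma]$.*

**Proof.** For part 1, take a proper modification of $U$ in which the complement of $U_1$ has normal crossings. Extend the coefficients by $Rj_*$ across the components over $U\setminus U'$, and by zero across the others. A regular form of top degree defines a class relative to any divisor. Hence $g^sg'^{s'}\omega$ is a class for this extension, and $\sigma$ is a functional on its cohomology with compact support.

The map can for $U_1$ factors through the map can for the extension. The latter is bijective after inverting linear forms that do not vanish on $s'=0$. Modulo $s'$ it maps to the original one. This proves part 1.

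In part 2, can factors in the same way through $H^d(\overline U,B;\mathcal V\otimes\mathcal L)$, which carries both the form and the cycle. ∎

By an *integral* we mean an absolutely convergent integral of a semialgebraic function over a semialgebraic set.

**Proposition 1.2.2.** *Every integral lifts to a matrix coefficient, or to a Hodge function if it has parameters. The lift is additive, multiplicative, and invariant under semialgebraic changes of variables. For the period of a graph it is the matrix coefficient of [BEK].*

*Fubini's theorem holds in the following form. Lift the inner integral of an iterated integral to a Hodge function. The series $Z$ of the outer integral is then a power series, and $Z(0)$ is the lift of the whole integral.*

**Proof.** After subdivision and passage to finite covers, we integrate an algebraic form over components of some $U(\mathbb R)$. Take a compactification with strict normal crossings over $\mathbb R$. A boundary component meeting the closure of the domain meets it in real codimension one. By convergence the form has no pole there. So Lemma 1.2.1(2) applies, and we define the lift to be $Z(0)$.

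Part 1 of the lemma gives additivity and independence of choices. The graph of a change of variables lies in a variety that is generically finite over both sides, so invariance follows by functoriality. Multiplicativity is the Künneth formula. The pair constructed in [BEK] is a pair $(\overline U,B)$ as in the lemma. All of this works over a dense open part of a parameter space.

For Fubini's theorem, shrink the base and use further variables $s'$ on the fibres. After inverting linear forms in $s'$, both direct images along the fibres agree and are concentrated in the middle degree. By the Leray isomorphisms, the total series $Z(s,s')$ is the series on the base applied to the series of the fibre. Now put $s'=0$. ∎

Volumes of spheres and simplices lift to units.

## 1.3 Single-valued iterated integrals

We use three letters $a,b,c$ and the forms
$$\alpha_a=\frac{dz}z,\qquad\alpha_b=\frac{dz}{z-1},\qquad\alpha_c=\frac{dz}{z(1-z)},$$
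and write $\alpha=\alpha(z)dz$. For a word $w$ in these forms, let $\mathcal I(t;w;z)$ be the coefficient of $w$ in $L(t)^{-1}L(z)$, where $L$ is Brown's series of single-valued multiple polylogarithms [Br1]. It is real analytic for $t,z\in\mathbb C\setminus\{0,1\}$ and has logarithmic growth of degree at most $|w|$. It vanishes at $z=t$ if $w$ is nonempty, and
$$\partial_z\mathcal I(t;w\alpha;z)=\mathcal I(t;w;z)\alpha(z),\qquad\partial_t\mathcal I(t;\alpha w;z)=-\alpha(t)\mathcal I(t;w;z).$$

An antiholomorphic function on $\mathbb C\setminus\{0,1\}$ with logarithmic growth is constant. So these properties characterize $\mathcal I$. They imply the usual rules for reversal and for Möbius transformations permuting $0,1,\infty$. They also give
$$\mathcal I(x;w_1\alpha w_2;z)=\frac1\pi\int_{\mathbb C}\mathcal I(x;w_1;t)\,\alpha(t)\,\mathcal I(t;w_2;z)\Bigl(\frac1{\bar z-\bar t}-\frac1{\bar x-\bar t}\Bigr)d^2t.\tag{1.1}$$
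Indeed, by induction on $w_2$, both sides have the same $\partial_z$ and vanish at $z=x$.

# Chapter 2. EZ

## 2.1 The graphs $EZ_n$

A *block* is a graph with four terminals labelled $0,1,\infty,z$. We identify the letters with the pairings
$$a=0\infty|1z,\qquad b=1\infty|0z,\qquad c=01|z\infty.$$
To *extend* a block at a terminal, attach a new edge there and move the label to its free end.

**Definition 2.1.1.** Let $w=x_0x_1\cdots x_m$, $m\ge1$, be a word with no two consecutive letters equal. We define a block $\Gamma(w)$.

Write $x_0=il|jk$ and $x_1=ij|kl$. Take three inner vertices $y,y_1,y_2$. Join $y$ to $i,l,y_1,y_2$, join $y_1$ to $i,j,k$, and join $y_2$ to $l,j,k$. Add the edge $ij$, extend at $i$, and extend at $j$. This is $\Gamma(x_0x_1)$.

At each stage two terminals $k,l$ have degree two and form a pair of the last letter. The other two have degree one. If the next letter pairs $l$ with $p$, add the edge $kp$ and extend at $k$.

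Any choices may be made arbitrarily. If $w$ ends in $a$, we relabel by a double transposition if necessary, so that $1$ and $z$ have degree two. This fixes the three letters.

**Definition 2.1.2.** Let $w_n$ be the letter $b$ followed by the alternating word of length $n$ in $a,c$ that ends in $a$. Take vertices $0,\infty,A,A_0,A_1,A_2,A_3$.

- Attach $\Gamma(ca)$ with its terminals $(0,1,\infty,z)$ at $(0,A_0,\infty,A_1)$.
- Attach $\Gamma(w_n)$ with its terminals at $(0,A_0,\infty,A_3)$.
- Add the edges $A_10$, $A_1A_2$, $A_2\infty$, $A_2A_3$, and join $A$ to $0,\infty,A_2,A_3$.

The result $\overline{EZ}_n$ is simple and 4-regular, with $n+16$ vertices. Put $EZ_n=\overline{EZ}_n-A$.

**Theorem 2.1.3.** *Part 1 of the Theorem holds.*

**Proof.** In $\Gamma(x_0x_1)$ let $i,j$ denote the former terminals. Apply
$$[y_1\,i;y\,j],\quad[y_2\,y;l\,j],\quad[y_1\,y_2;j\,k],\quad[y_1\,j;k\,l],$$
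keeping the first name for each contracted vertex. This leaves one vertex $y_1$ joined to the four terminals, together with the edge $kl$. For each further letter, $[y_1\,k;l\,p]$ restores this shape.

Let $A'$ and $A''$ be the vertices left from $\Gamma(ca)$ and $\Gamma(w_n)$. Apply $[A'A_1;A_0\,0]$ and $[A''A_0;A_3\,0]$. We obtain the complement of the 7-cycle $(A_2,A'',A,A',A_3,\infty,0)$. This is the completion of $ZZ_5$. It is vertex transitive and reduces to $K_5$.

No reduction used so far contracts an edge at $A$ or at a neighbour of $A$. So the same reductions lead from $EZ_n$ to $ZZ_5$. For $ZZ_5$ one has $c_2=-1$ [LMY] and $H^8_{prim}(X)\cong\mathbb Q(-2)$ ([Do], Section 2.1). By duality $H^9(\mathbb P^9\setminus X)\cong\mathbb Q(-7)$. Now apply Theorem 1.1.1. ∎

## 2.2 The period of $EZ_n$

We work in position space, where an edge $ij$ contributes $1/x_{ij}^2=|x_i-x_j|^{-2}$ with $x_i\in\mathbb R^4$. This changes the lift only by a unit. To see this, integrate $(\sum_ex_e^2/t_e)^{-N}$ over the simplex with coordinates $1/t_e$ and over the projective space of positions. Fibrewise linear changes of variables in the two factors give the two forms of the period. This is the Schwinger trick of [BEK], Section 6. By an inversion, any vertex of $\overline{EZ}_n$ may be placed at infinity [Sch1].

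For four terminals and a letter $x=ij|kl$, put $d_x=x_{ij}^2x_{kl}^2$. Define $z$ in the upper half plane $\mathbb H$ by
$$u=|z|^2=d_b/d_c,\qquad v=|1-z|^2=d_a/d_c.$$
The quantity $\Lambda=d_c\,\mathrm{Im}\,z$ is symmetric in $d_a,d_b,d_c$. Permutations of the letters act on $\mathbb H$ by isometries, and they permute the operators
$$T_x\phi(z)=\int_{\mathbb H}\phi(\zeta)\log\frac{|z-\bar\zeta|^2}{|z-\zeta|^2}\,|\alpha_x(\zeta)|^2d^2\zeta.$$
Here the logarithm is read as an integral of $dt/t$.

Let $\Delta$ be the set of $(z_1,z_2,z_3)\in\mathbb H^3$ with $|z_1z_2|=|z_3|$ whose arguments satisfy
$$|\theta_1-\theta_2|<\theta_3<\min(\theta_1+\theta_2,\ 2\pi-\theta_1-\theta_2).$$
Let $(\phi_1*\phi_2)(z_3)$ be the integral of $\phi_1(z_1)\phi_2(z_2)\,d\log|z_1|\,d\theta_1d\theta_2$ over the fibre of $\Delta$. Define
$$D=T_c(\mathrm{Im}\,z),\qquad f=D/v,\qquad Q=f*f,\qquad J=(1-u)Q.$$
The function $D$ is a positive multiple of the Bloch–Wigner dilogarithm, and $Q$ corresponds to the Easy integral.

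Let $Q_{xy}$ and $J_{xy}$ be the transforms of $Q_{ab}=Q$ and $J_{ab}=J$ under the permutation taking $(a,b)$ to $(x,y)$. For $w=x_0\cdots x_m$ put
$$P_{-1}=Q_{x_0x_1},\qquad P_i=T_{x_i}P_{i-1},\qquad P_w=P_m.$$
The functions $Q$ and $P_i$ are positive on $\mathbb H$.

The function $t\mapsto\int_0^\pi f(e^{t+i\theta})d\theta$ is square integrable. For every $\delta>0$ it is $O(e^{(1-\delta)t})$ at $-\infty$ and $O(e^{-(3-\delta)t})$ at $+\infty$. Its convolution square bounds $Q$, so
$$Q=O\bigl(\min(|z|^{1/2},|z|^{-5/2})\bigr).\tag{2.1}$$
By induction each density $P_{i-1}|\alpha_{x_i}|^2$ lies in some $L^p$, $p>1$, on the sphere. Each $P_i$, $i\ge0$, is then Hölder continuous and vanishes on the real line.

**Proposition 2.2.1.** *Up to a unit, the motivic period of $EZ_n$ gives the lift of*
$$\int_{\mathbb H}(f*P_{cac})(z)\,P_{w_n}(z)\,\frac{d^2z}v.\tag{2.2}$$

**Proof.** We use two rules. Each is a change of variables that splits off a circle.

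First, extension at $i$ turns an amplitude $\phi/(\Lambda x_{ij}^2x_{ik}^2)$ into $T_x\phi/(\Lambda x_{jk}^2)$, where $x=jk|il$. By conformal covariance take $(i,j,k,l)=(z,0,\infty,1)$. The volume element of the integrated vertex is $(\mathrm{Im}\,\zeta)^2d^2\zeta$ times that of a 2-sphere. The integral of the new propagator over this sphere is
$$\frac{\pi}{\mathrm{Im}\,z\;\mathrm{Im}\,\zeta}\log\frac{|z-\bar\zeta|^2}{|z-\zeta|^2}.$$
This proves the rule. In particular, a vertex joined to the four terminals has amplitude $D/\Lambda$.

Second, take two points of $S^3$ at distance $\theta_3$, and let $\theta_1,\theta_2$ be the distances from them. The volume element becomes $2\pi\sin\theta_1\sin\theta_2\,d\theta_1d\theta_2/\sin\theta_3$. Hence integrating $\phi_1(z_1)\phi_2(z_2)/(|y|^4\,\mathrm{Im}\,z_1\,\mathrm{Im}\,z_2)$ over $y\in\mathbb R^4$ gives $(\phi_1*\phi_2)(z_3)/\mathrm{Im}\,z_3$. Here $z_2$ describes $y$ relative to the vertex $1$, and $z_1$ describes the vertex $z_3$ relative to $y$.

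By the second rule, the three vertices $y,y_1,y_2$ of a block give $Q_{x_0x_1}/(\Lambda x_{ik}^2x_{jl}^2)$. By the first rule, $\Gamma(w)$ has amplitude $P_w/(\Lambda x_{kl}^2)$, where $k,l$ are its terminals of degree two.

Now put $A_0=1$. Integration over $A_1$ turns $P_{ca}$ into $P_{cac}$. Integration over $A$ and $A_2$ gives $f*P_{cac}$. Integration over $A_3$ gives (2.2). ∎

## 2.3 Variations attached to blocks

Let $S=(\mathbb P^1\setminus\{0,1,\infty\})^2$, with coordinates $z,z'$ and with the real structure whose real points are $z'=\bar z$. Thus $u=zz'$ and $v=(1-z)(1-z')$. We write $\partial,\partial'$ for the two holomorphic derivatives. Put
$$q_a=1-u,\qquad q_b=1-v,\qquad q_c=v-u=1-z-z'.$$
The curve $C_x=\{q_x=0\}$ is the graph of an involution $\iota_x$, namely $1/z$, $z/(z-1)$ and $1-z$ for $x=a,b,c$. We extend $D,f,Q,J,P_i$ to the lower half plane as odd functions.

A section $\phi$ of a unipotent mixed Tate variation is *pure* if, for some $k$, the variation has weights $\le2k$, the section lies in $F^k$, and its image in $\mathrm{gr}^W_{2k}$ is a constant multiple of a rational flat vector. Such a section extends to Deligne's canonical extension.

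For $C=C_x$, push $S(\mathbb R)$ slightly off $C$, to the side $\mathrm{Im}\,q_x>0$. We obtain a surface $\Sigma\subset S\setminus C$, closed in $S$, on which $z$ and $z'$ are both injective. A Hodge function is *pure on $S\setminus C$* if it is represented there by a pure section, with $\sigma$ defined on all of $\Sigma$. *Pure on $S$* has the same meaning with $C=\emptyset$. The minimal variation of a nonzero pure function has a top weight piece of rank one.

**Lemma 2.3.1.** *The function $D$ is pure on $S$. The functions $J_{x_0x_1}$ and $P_i$, $i\ge0$, are pure on $S\setminus C_{x_0}$. As Hodge functions,*
$$\partial\partial'P_i\doteq\alpha_{x_i}(z)\alpha_{x_i}(z')P_{i-1}.\tag{2.3}$$

**Proof.** Consider a family of complements of affine hyperplane arrangements of dimension $d$ and constant combinatorial type. Its $i$-th cohomology is constant of type $(i,i)$. Multiply a pure section on the total space by $g^s$ and by a rational combination of $d\log$ forms of degree $d$. The result is a pure section of the $d$-th direct image with coefficients in $\mathcal L/(s)^K$. We apply this observation together with Proposition 1.2.2.

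*The operators $T_x$.* Let $\phi$ be odd, and suppose that $\phi\,\alpha_x(z)\alpha_x(z')\,dz\,dz'$ is a pure function on $S\setminus C$ times a $d\log$ form. Then
$$T_x\phi(z)=-\int_{\mathbb C}\phi(\zeta)\log|z-\zeta|^2\,|\alpha_x(\zeta)|^2d^2\zeta.$$
The fibre is $S$ minus $C$ and the lines $\zeta=z$, $\zeta'=z'$. In the coordinates $(\zeta,\iota\zeta')$ the curve $C$ is the diagonal. So this is a line arrangement, of constant type for $(z,z')\in S\setminus C$. The cycles $\Sigma\setminus\{(z,z')\}$ define $\sigma$ over $\Sigma$. Hence $T_x\phi$ is pure.

Applying $\partial$ replaces the logarithm by $1/(z-\zeta)$. Let $s_0$ be the regularizing exponent of $|z-\zeta|^2$. Applying $\partial'$ then gives the kernel $s_0|z-\zeta|^{2s_0-2}$. The polar part at $s_0=0$ of the regularized cycle is the torus $|\zeta-z|=|\zeta'-z'|=\epsilon$, with coefficient $\pm(e^{2\pi is_0}-1)^{-1}$. Integration over this torus is the double residue, which is a morphism of variations. Hence $\partial\partial'T_x\phi\doteq\alpha_x(z)\alpha_x(z')\phi$.

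This applies to $D$, because $(z-z')\alpha_c(z)\alpha_c(z')\,dz\,dz'$ is a $d\log$ form. It applies to all $P_i$ once $J$ is known to be pure, because $dz\,dz'/(u(1-u))$ is a $d\log$ form too.

*The function $J$.* Put $h(z)=\int_{\mathbb C}f(\zeta)f(z/\zeta)\,d^2\zeta/|\zeta|^2$. The rational part of the integrand is
$$\frac1v\,d\log\frac{\zeta-z}{\zeta-1}\wedge d\log\frac{\zeta'-z'}{\zeta'-1}.$$
So $vh$ is pure on $S$. Folding both angles into $(0,\pi)$ shows that
$$Q(re^{i\theta})=\frac12\int_\theta^{2\pi-\theta}h(re^{i\vartheta})\,d\vartheta\qquad(0<\theta<2\pi).$$
On the conic $\zeta\zeta'=u$, the form $(1-u)\,d\vartheta/v$ is a constant multiple of $d\log\frac{\zeta-u}{\zeta-1}$. Thus $J$ is a pure section of the cohomology of $\mathbb P^1\setminus\{0,1,u,\infty\}$ relative to the two labelled points $z,z'$, with coefficients in the variation of $vh$. This is a variation on $S\setminus C_a$.

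The path runs through the negative axis, so it is not pinched at $u=1$, from either side. Across the positive axis $\sigma$ changes by a multiple of the full circle. The integral of $h$ over that circle is zero as a Hodge function, because $f$ is odd. So $\sigma$ is defined on all of $\Sigma$ after passing to the subvariation generated by $J$. ∎

Fix $w$ and write $C=C_{x_0}$, $q=q_{x_0}$, $\iota=\iota_{x_0}$ and $j:S\setminus C\to S$. Let $\mathcal A_w$ be the minimal variation of $J_{x_0x_1}$, twisted so that its top piece is $\mathbb Q(1)$. Let $\mathcal V_i$ be the minimal variation of $P_i$. By (2.3), after suitable twists,
$$\mathcal A_w\subset\mathcal V_0\subset\dots\subset\mathcal V_m=:\mathcal V_w,$$
compatibly with $\sigma$.

**Lemma 2.3.2.** *The variation $\mathcal V_w/\mathcal A_w$ extends to $S$.*

**Proof.** Near $C$, pair $P_i$ with a flat functional that kills $\mathcal A_w$. The result $\psi$ is a polynomial in $\log q$ with holomorphic coefficients. By induction and (2.3), $\partial\partial'\psi$ is holomorphic.

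Suppose that $\psi$ has degree $e\ge1$ and leading coefficient $\varphi$. Then $\partial\partial'\varphi=0$. The absence of poles in the coefficient of $\log^{e-1}q$ shows that $q^2$ divides $\varphi$. Since $C$ is transversal to both coordinate directions, $\varphi=0$. So no logarithm occurs.

Thus $P_i$ lies in the largest local subsystem of $\mathcal V_i/\mathcal A_w$ that extends across $C$. This subsystem is a subvariation by [HZ], and $P_i$ generates $\mathcal V_i$. ∎

Let $\mathcal M_w\subset Rj_*\mathcal V_w$ be the inverse image of this extension. The logarithm of the monodromy around $C$, followed by the top projection of $\mathcal A_w$, gives a morphism
$$\kappa:(\mathcal V_w/\mathcal A_w)|_C\longrightarrow\mathbb Q(0).$$
Let $\mathcal B_w$ be the quotient of $\mathcal V_w/\mathcal A_w$ by its part of negative weight. Recall that $Rj_*\mathbb Q(e)$ is an extension of $\mathbb Q_C(e-1)[-1]$ by $\mathbb Q_S(e)$. We obtain two facts.

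- **(M1)** The constituents of $\mathcal M_w$ are Tate twists of $\mathbb Q_S$, and modules $\mathbb Q_C(e)[-1]$ with $e\ge0$. The value $e=0$ occurs exactly once.
- **(M2)** The module $\mathcal M_w$ has the quotient $\mathcal N_w=[\mathcal B_w\xrightarrow{\kappa}\mathbb Q_C]$.

The vector bundle of $\mathcal B_w$ is $W_0\oplus F^1$, and $W_0$ is constant. Let $\tilde\kappa$ be the holomorphic functional equal to $\kappa$ on $W_0$ and zero on $F^1$. It agrees with $\kappa$ along $C$. Define a function on the complex surface $S(\mathbb C)$ by
$$\Phi_w=\overline{\tilde\kappa(\overline{P_w})}.$$

**Lemma 2.3.3.** *Up to a nonzero constant,*
$$\Phi_w(z,z')=\mathcal I(\iota z';\ \iota^*\alpha_{x_m}\cdots\iota^*\alpha_{x_1}\,\alpha_{x_0}\,\alpha_{x_1}\cdots\alpha_{x_m};\ z).$$

**Proof.** Define $\Phi_i$ in the same way from $P_i$. It is single-valued with logarithmic growth. Holomorphic derivatives act only on $P_i$, so the $\Phi_i$ satisfy (2.3), with $\Phi_{-1}=0$.

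To find the values on $C$, extend the top projection of $\mathcal A_w$ to a local flat functional on $\mathcal V_w$. Its value on $P_i$ is a nonzero constant times $\kappa(P_i)\log q$, plus a holomorphic function. Here $\kappa$ is continued flatly off $C$. Now compare poles in (2.3). For $i\ge1$, the function $\kappa(P_i)$ vanishes to second order on $C$. For $i=0$ it vanishes on $C$, and its differential there is a nonzero constant multiple of $\alpha_{x_0}(z)dz+\alpha_{x_0}(z')dz'$. For example, if $x_0x_1=ab$, the source term is a multiple of $1/(u(1-u))$, and $\kappa(P_0)$ agrees to first order with a multiple of $\log u$.

The stated iterated integrals satisfy the same equations and have the same first order data on $C$. By induction the difference is killed by $\partial\partial'$. Its $\partial'$-derivative is antiholomorphic in $z$, has logarithmic growth, and vanishes at $z=\iota z'$. So that derivative is zero. The same argument in $z'$ shows that the difference is zero. ∎

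From now on we normalize $\Phi_w$ to be this iterated integral.

# Chapter 3. The elliptic curve

## 3.1 Cohomology

Let $T\subset(\mathbb G_m^2)^3$ be the five-dimensional torus $u_1u_2=u_3$, with invariant volume form $\Omega_T$. Let $U$ be the complement of the ten subtori
$$z_i=1,\quad z_i'=1\quad(i=1,2,3),\qquad z_3\in\{z_1z_2,\ z_1z_2',\ z_1'z_2,\ z_1'z_2'\}.$$
Then $\Delta$ is a component of $U(\mathbb R)$. The projection $U\to S\times S$ to the last two factors is smooth. Let $V_2\subset U$ be given by $q_c(z_2,z_2')=0$, and $V_3\subset U$ by $q_b(z_3,z_3')=0$. Put $U'=U\setminus(V_2\cup V_3)$.

Let $\mathcal D$ be the minimal variation of $D$, twisted so that its top piece is $\mathbb Q(0)$. For large $K$ put
$$M=H^5\bigl(U,(\mathcal D\boxtimes\mathcal M_{cac}\boxtimes\mathcal M_{w_n})\otimes\mathcal L/(s)^K\bigr),\qquad\omega=g^s\,D\,P_{cac}\,P_{w_n}\,\frac{u_3\,\Omega_T}{v_1v_3}.$$

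By Lemma 2.3.1 we may push $\Delta$, with its coefficients, off $V_2$ and $V_3$. We obtain a cycle in $U'$ that is closed in $U$. As a locally finite cycle in $U'$, it is homologous to the sum of the real chambers of $\Delta$. The constant term of its regularization defines a functional $\sigma$ on $M$. By Lemma 1.2.1(1) and Propositions 1.2.2 and 2.2.1, the matrix coefficient of the motivic period of $EZ_n$ is
$$[M,\omega,\sigma]\tag{3.1}$$
up to a unit.

**Proposition 3.1.1.** *Every non-Tate constituent of $M$ is $H^1(E)(-e)$ with $e\le2$. The value $e=2$ occurs at most once.*

**Proof.** By (M1), the coefficients are built from Tate twists of $\mathbb Q_U$, $\mathbb Q_{V_2}[-1]$, $\mathbb Q_{V_3}[-1]$, and from $\mathbb Q_{V_2\cap V_3}(e)[-2]$ with $e\ge0$. The last module occurs once with $e=0$. By Poincaré duality it is enough to prove two claims:

- the cohomology with compact support of $U$, $V_2$ and $V_3$ is mixed Tate;
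- that of $V_2\cap V_3$ has, in all degrees together, at most one non-Tate constituent, namely $H^1(E)$.

Let $V$ be one of these four varieties and $\overline V$ its closure in $T$. The groups $H_c^*(\overline V\cap T_I)$ form the first page of a spectral sequence for $H_c^*(V)$. Here $T_I$ runs through the intersections of the ten subtori.

Six of the ten equations say that $z_1$ equals one of
$$1,\quad u_3/u_2,\quad z_3/z_2,\quad z_3/z_2',\quad z_3'/z_2,\quad z_3'/z_2'.$$
So $T_I$ is isomorphic to $H$ or $H\times\mathbb G_m$, where $H\subset\mathbb G_m^4$ is defined by some of the characters
$$z_i,\ z_i',\ \frac{z_i}{z_i'}\ \ (i=2,3),\qquad\frac{z_3}{z_2},\ \frac{z_3}{z_2'},\ \frac{z_3'}{z_2},\ \frac{z_3'}{z_2'},\qquad\frac{z_3}{z_3'}\Bigl(\frac{z_2}{z_2'}\Bigr)^{\pm1},\qquad\frac{u_3}{u_2}.$$
For $V=U$ we get unions of tori.

For $V=V_2$ or $V_3$, project $H$ to the factor $\mathbb G_m^2$ containing the curve. If the projection is not surjective, its image meets the curve in a finite set, and we again get tori. If it is surjective, its kernel is defined by some of $z,z',z/z',zz'$ and has at most two components. We then get a principal torus bundle over an unramified cover of $\mathbb P^1\setminus\{0,1,\infty\}$ of degree at most two. Such a cover has genus zero.

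For $V=V_2\cap V_3$, note that each of $z,z',z/z'$ has degree one on both $C_c$ and $C_b$. So every listed character except the last cuts out at most a rational curve in $C_c\times C_b$. The last character occurs alone only for $T_I=\{z_1=z_1'=1\}$. It then cuts out $z_2(1-z_2)=z_3^2/(z_3-1)$, which is an open part of $E$. ∎

## 3.2 Betti class for $EZ_n$

Put
$$\eta=\frac{u_3\,\Omega_T}{v_1\,q_c(z_2,z_2')\,q_b(z_3,z_3')}.$$
On the finite cover $u_2=x(1-x)$, $u_3=y^2/(y-1)$, partial fractions give
$$\eta=\pm\,d\log\frac{z_1-u_1}{z_1-1}\wedge d\log\frac{z_2-x}{z_2-\iota_cx}\wedge d\log\frac{z_3-y}{z_3-\iota_by}\wedge\frac{dx\wedge dy}{x(1-x)(y-1)-y^2}.\tag{3.2}$$
On $\mathbb P^2$, the last factor has only a simple pole along the smooth cubic $E$. So $\eta$ is logarithmic, and its class on the cover has weight at most $9$. Pull-back along a generically finite map is injective on $\mathrm{gr}^W_{10}H^5$. Hence $[\eta]\in W_9H^5(U')$.

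**Theorem 3.2.1.** *The Hodge structure $H^1(E)(-2)$ is a constituent of $M/\sigma^\perp$.*

**Proof.** Let $J_2$ and $J_3$ be the pure sections generating $\mathcal A_{cac}$ and $\mathcal A_{w_n}$. Put $\omega_0=g^sDJ_2J_3\,\eta$. This is a class in
$$H^5\bigl(U',(\mathcal D\boxtimes\mathcal A_{cac}\boxtimes\mathcal A_{w_n})\otimes\mathcal L/(s)^K\bigr),$$
and this group maps to $M$. The coefficients have top piece $\mathbb Q(2)$. Since the sections are pure and $\eta$ is logarithmic, $\omega_0\in F^3$. The group has weights $\le6$, and its piece of weight $6$ injects into $\mathrm{gr}^W_{10}H^5(U')(2)$. So $\omega_0\in W_5$.

On $\mathbb H$ we have $J/(d_c-d_b)=Q/d_c>0$. By (2.1) and $d_a\le2(d_b+d_c)$, this function is $O(1/(d_a+d_b+d_c))$. Permuting the letters shows that $J_2/q_c$ and $J_3/q_b$ have constant sign and are $O(1/(1+u))$. Thus $DJ_2J_3\eta$ has constant sign on $\Delta$, and its density is
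$$O\Bigl(f(z_1)\,\frac1{1+u_2}\,\frac{u_3}{1+u_3}\Bigr).$$
This bound is locally in $L^{3/2}$ and decays exponentially in $(\log u_1,\log u_2)$. The integral of $\omega_0$ therefore converges absolutely for $s$ near $0$, and $\sigma(\omega_0)\ne0$.

Consequently $F^3\cap W_5\ne0$ in $M/\sigma^\perp$. A mixed Tate structure has $F^3\cap W_5=0$, and $H^1(E)(-e)$ has $F^3=0$ for $e<2$. The theorem follows from Proposition 3.1.1. ∎

## 3.3 De Rham class for $EZ_n$

**Theorem 3.3.1.** *For all sufficiently large $n$, the Hodge structure $H^1(E)(-2)$ is a constituent of $\langle\omega\rangle$.*

**Proof.** *Step 1. Reduction to an integral.* Let $Y$ be the locus $z_1=z_1'=1$ in $T$, minus the other eight subtori. It is an open part of the threefold $u_2=u_3$. The closures of $V_2$ and $V_3$ cut out transversal smooth divisors on $Y$, which we denote by the same letters.

Reduce modulo $s$, project $\mathcal D$ to $\mathbb Q(0)$, apply (M2), and take the double residue along $Y$. This gives a morphism
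$$M(2)\longrightarrow M'=H^3(Y,\mathcal N_{cac}\boxtimes\mathcal N_{w_n}).$$
Up to a nonzero constant, the image of $\omega$ is
$$\omega'=P_{cac}P_{w_n}\,\frac{dz_2}{z_2}\wedge\frac{dz_3\wedge dz_3'}{v_3}.$$

The group $M'$ is built from $H^3(Y)$, $H^2(V_i)$ and $H^1(V_2\cap V_3)$ with coefficients of weights $\ge0$. So it has weights $\ge1$. Suppose that $\langle\omega\rangle$ has no constituent $H^1(E)(-2)$. By Proposition 3.1.1, $\langle\omega'\rangle$ is then mixed Tate with positive weights. It lies in $F^1$ and is stable under complex conjugation. Hence $\overline{\omega'}\in F^1M'$.

Consider
$$\lambda=(\tilde\kappa\otimes\tilde\kappa)\,\mathrm{Res}_Y\eta,\qquad\mathrm{Res}_Y\eta=\pm\frac{dz_2}{z_2\,q_c(z_2,z_2')}\wedge\frac{dz_3\wedge dz_3'}{q_b(z_3,z_3')}.$$
By (3.2), the residue pulls back to the product of two $d\log$ forms and a holomorphic form, on $\mathbb P^1\times\mathbb P^1\times E$. Every divisorial valuation along which it has a pole is therefore centred at the generic point of $V_2$, $V_3$ or $V_2\cap V_3$. So it has no pole on the boundary of a normal crossings compactification of $(Y,V_2\cup V_3)$.

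We compute $M'$ with the smooth logarithmic complex of [Bu], tensored with the canonical extension of $\mathcal B_{cac}\boxtimes\mathcal B_{w_n}$. We take the forms whose restriction to $V_i$ is killed by the corresponding $\kappa$. This complex is stable under conjugation, because the monodromy is unipotent.

The integral $\beta\mapsto\int_{Y(\mathbb C)}\lambda\wedge\beta$ converges on this complex. It vanishes on exact forms by Stokes' theorem: the boundary contributes nothing since $\lambda$ has no pole there, and $V_i$ contributes nothing since $\tilde\kappa=\kappa$ there. It also vanishes on $F^1$. Our supposition thus implies $\int\bar\lambda\wedge\omega'=0$. Explicitly, it implies the vanishing of
$$\rho_n=\int_{\mathbb C^2}\mathcal G(zz')\,\frac{\Phi_{w_n}(z,z')}{\overline{q_b(z,z')}}\,\frac{d^2z\,d^2z'}{(1-z)(1-z')},\qquad\mathcal G(u)=\int_{\mathbb C}\frac{\Phi_{cac}(y,u/y)}{\overline{1-y-u/y}}\,\frac{d^2y}{|y|^2}.$$
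It remains to prove that $\rho_n\ne0$ for large $n$.

*Step 2. The function $\mathcal G$.* By Lemma 2.3.3,
$$\Phi_{cac}(y,y')=\pm\,\mathcal I(1-y';\alpha_c\alpha_b\alpha_c\alpha_a\alpha_c;y).$$
This vanishes on $y+y'=1$. Hence $\mathcal G$ is locally bounded on $\mathbb C^*$, including at $u=1/4$, where the two zeros of the denominator meet. Scaling $y$ by $\sqrt u$ gives $\mathcal G(u)=O(|u|^{-1/2}\log^5|u|)$ at infinity.

For $|y|,|y'|\le1/4$ put $\ell=\log|y|^2$ and $\ell'=\log|y'|^2$. Split the path at tangential base points at $1$ and $0$. The terms of degree five in $\ell,\ell'$ come from cutting the word into a part whose letters are all singular at $1$ and a part whose letters are all singular at $0$. There are two such cuts, and they give $\pm\ell^2\ell'^2(\ell+\ell')/12$. On the annulus $4|u|<|y|<1/4$ the denominator is $1+O(|y|+|y'|)$. The complement of the annulus contributes $O(|\log|u||^5)$. Therefore
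$$\mathcal G(u)=\pm\frac\pi{360}\bigl(\log|u|^2\bigr)^6+O\bigl(|\log|u||^5\bigr)\qquad(u\to0).\tag{3.3}$$

In particular $\mathcal G(u)=O(|u|^{-\delta})$ on $\mathbb C^*$ for every $0<\delta<1/2$. So the symmetric form
$$\mathsf B(k,k')=\int_{\mathbb C^2}\mathcal G(zz')\,\frac{k(z)k'(z')}{(1-z)(1-z')}\,d^2z\,d^2z'$$
is continuous for the norm $\|k\|=\int|k(z)|\,|z|^{-\delta}|1-z|^{-1}d^2z$. We take $\delta=1/20$ unless stated otherwise.

*Step 3. Summation over $n$.* Let $w_n'$ be the alternating part of $w_n$, with $w_0'$ empty. Put
$$R_h(t)(z)=\frac1{\bar z-\bar t}\sum_{n\ge0}h^n\,\mathcal I(t;w_n';z),\qquad\mathcal R(h,h')=\int_{\mathbb C}\mathsf B\bigl(R_h(t),R_{h'}(\iota_bt)\bigr)\frac{d^2t}{|1-t|^2}.$$
Apply (1.1) to the middle letter $\alpha_b$ of $\Phi_{w_n}$, and use
$$\iota_bz'-z=\frac{q_b(z,z')}{z'-1},\qquad\iota_bz'-t=\frac{(1-t)(z'-\iota_bt)}{z'-1}.$$
We find that $\pm\pi\rho_n$ is the coefficient of $(hh')^n$ in $\mathcal R$. The estimates in Step 4 justify the interchanges.

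The sums over alternating words ending in $c$ and in $a$ form a row vector $(y^c,y^a)$ satisfying
$$z(1-z)\,\partial y^c=h\,y^a,\qquad z\,\partial y^a=h\,y^c.$$
Put $\varphi(x)={}_2F_1(h,-h;1;x)$ and $\psi(x)=hx\,{}_2F_1(1+h,1-h;2;x)$. Then $x\varphi'=-h\psi$ and $(1-x)\psi'=h\varphi$. So the system has the holomorphic solutions
$$\mathbf y_\infty=\bigl(\psi(1/z),\varphi(1/z)\bigr),\qquad\mathbf y_1=\bigl(\varphi(1-1/z),\psi(1-1/z)\bigr),$$
with principal branches on $(1,\infty)$. They are entire in $h$, and their determinant is $\pm\sin(\pi h)/(\pi h)$.

The monodromy at $1$ fixes $\mathbf y_1$ and adds a multiple of it to $\mathbf y_\infty$. At infinity the roles are reversed. Hence the matrix
$$H(z)=\mathbf y_1(\bar z)^T\mathbf y_\infty(z)+\mathbf y_\infty(\bar z)^T\mathbf y_1(z)$$
is single-valued. It is invertible for $|h|<1$ and grows logarithmically at $1$ and $\infty$. Put $e_\pm=(1,\pm1)$. The uniqueness in Section 1.3 gives
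$$R_h(t)(z)=\frac{\bigl(e_+H(t)^{-1}H(z)\bigr)^a}{\bar z-\bar t},$$
where the superscript denotes the second component. We also put $k_h(z)=(e_+H(z))^a/\bar z$.

For $2h\notin\mathbb Z$ there are solutions $\mathbf y_\pm=z^{\pm h}(e_\pm+O(z))$ at $0$. Single-valuedness gives
$$H(z)=\sum_\pm\beta_\pm(h)\,\mathbf y_\pm(\bar z)^T\mathbf y_\pm(z),\qquad\beta_\pm(h)\ne0.\tag{3.4}$$

*Step 4. The first pole of $\mathcal R$.* Cut the disc $|h|\le11/20$ along $\mathrm{Re}\,h=1/4$ into a left and a right part. Their boundaries contain no half-integers. Since $e_+e_-^T=0$, formula (3.4) gives the following estimates, uniformly on these boundaries, for $|t|,|z|\le1/2$:
$$e_+H(t)^{-1}=\frac{|t|^{-2h}}{2\beta_+}e_++O(|t|^{-1/10}),\qquad H(z)=O(|z|^{-11/10}),$$
$$\bar z\,k_h(z)=O\bigl(|z|^{2\mathrm{Re}\,h}+|z|^{-1/10}\bigr).$$
For $\mu<2$ we have $\int_{|z|<1/2}|z|^{-\mu}|z-t|^{-1}d^2z=O(1+|t|^{1-\mu})$, with an extra logarithm near $\mu=1$. It follows that, in norm and for $|t|\le1/4$,
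$$R_h(t)=\frac{|t|^{-2h}}{2\beta_+}\,\frac{\bar z\,k_h}{\bar z-\bar t}+O(|t|^{-1/4}).$$

On the left part this is $O(|t|^{-1/2})$. On the right part, $\|\bar t\,k_h/(\bar z-\bar t)\|=O(|t|^{17/20})$, and so
$$R_h(t)=|t|^{-2h}\,\tilde k_h+O(|t|^{-1/4}),\qquad\tilde k_h=k_h/(2\beta_+).\tag{3.5}$$
By the maximum principle both estimates hold in the interiors too. There $\tilde k_h$ is holomorphic, being the uniform limit of $|t|^{2h}R_h(t)$.

As $t\to1$, the norm of $R_h(t)$ grows at most like a power of a logarithm. As $t\to\infty$ it is $O(|t|^{-\delta/2})$. Since $\iota_b$ exchanges $1$ and $\infty$, the part $|t|\ge1/5$ of the integral $\mathcal R$ is holomorphic on the bidisc of radius $11/20$.

Near $0$ we have $\iota_bt=-t+O(t^2)$. By the estimates above, the only term that can fail to be integrable is $|t|^{-2h-2h'}\mathsf B(\tilde k_h,\tilde k_{h'})$, and only when both $h$ and $h'$ lie in the right part. Integrating it shows that $(1-h-h')\mathcal R$ is holomorphic on the bidisc. Its restriction to $h+h'=1$ is
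$$\varrho(h)=\pi\,\mathsf B(\tilde k_h,\tilde k_{1-h}).$$

*Step 5. The residue is not identically zero.* By (3.4), near $z=0$,
$$k_h(z)=\gamma(h)|z|^{-2h}+O\bigl(|z|^{1-2\mathrm{Re}\,h}+|z|^{2\mathrm{Re}\,h-1}\bigr)$$
for some $\gamma(h)$. We use the maximum principle at $h=1/2$ and decrease $\delta$ as needed. This shows that $\mathsf B(k_h,k_{1-h})$ is holomorphic for $0<\mathrm{Re}\,h<1$. We evaluate it at $h=1-\epsilon$ as $\epsilon\to0^+$.

The explicit solutions give $k_1=2(z-1)/|z|^2$ and $k_0=1/\bar z$. Apply the maximum principle on circles of radius $1/20$ around $h=1$ and $h=0$. Near $z=0$ we obtain, uniformly in $\epsilon$,
$$k_{1-\epsilon}=(-2+o(1))|z|^{-2+2\epsilon}+O(|z|^{-11/10}),\qquad k_\epsilon=O(|z|^{-11/10}).$$
Since $(1-x)\psi'=h\varphi$ and $\varphi(1)=\sin(\pi h)/(\pi h)$, at infinity we have
$$\bar z\,k_h(z)=\nu(h)+\frac{\sin\pi h}\pi\log|z|^2+O\bigl(|z|^{-1}\log|z|\bigr),$$
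with $\nu$ entire and $\nu(0)=1$.

Split off the leading term of $k_{1-\epsilon}/(1-z)$ on $|z|<1$, and the two leading terms of $k_\epsilon/(1-z')$ on $|z'|>1$. The rest of $k_{1-\epsilon}$ has bounded norm, as does $k_\epsilon$, so it contributes $O(1)$. The rest of $k_\epsilon/(1-z')$ has bounded logarithmic moments, so it contributes $O(\epsilon^{-7})$ by (3.3).

For the leading terms put $\tau=-\log|z|^2$ and $\tau'=\log|z'|^2$. By (3.3) and the decay of $\mathcal G$ at infinity, their contribution is asymptotic to a nonzero constant times
$$\int_{\tau>\tau'>0}(\tau-\tau')^6e^{-\epsilon\tau}(1+\epsilon\tau')\,d\tau\,d\tau'=2\cdot6!\,\epsilon^{-8}.$$
Hence $\mathsf B(k_h,k_{1-h})$ is not identically zero, and neither is $\varrho$.

*The last step.* We extract the diagonal coefficients of $\mathcal R$ by the method of [PW]. The line $h+h'=1$ meets the closed bidisc of radius $1/2$ only at $(1/2,1/2)$. In Cauchy's formula take $|h|=1/2$ and move the circle for $h'$ slightly beyond radius $1/2$. The residue is picked up only for $h$ on a short arc through $1/2$. Thus, for some $c_0<4$,
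$$\pm\pi\rho_n=\frac1{2\pi i}\int_{\mathrm{arc}}\frac{\varrho(h)\,dh}{(h(1-h))^{n+1}}+O(c_0^n).$$
Since $\mathsf B$ is symmetric, $\varrho(h)=\varrho(1-h)$. By Step 5, the order of vanishing of $\varrho$ at $1/2$ is a finite even number $2e$. Laplace's method gives
$$|\rho_n|\sim c_1\,4^n\,n^{-e-1/2},\qquad c_1>0.$$
So $\rho_n\ne0$ for all large $n$, and Step 1 proves the theorem. ∎

We can now prove part 2 of the Theorem of the Introduction. By Proposition 3.1.1 and Theorem 3.2.1, the constituent $H^1(E)(-2)$ occurs exactly once in $M$ and does not occur in $\sigma^\perp$. By Theorem 3.3.1 it occurs in $\langle\omega\rangle$ for large $n$. It therefore occurs in the minimal object of (3.1). A Tate twist of this minimal object is a subquotient of every mixed Hodge structure through which the motivic period of $EZ_n$ factors. ∎
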